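# The relaxation time of the low-temperature Ising model on $\mathbb Z^d$, up to a constant factor

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cerf and Manzo proved that, for a sufficiently small field $h$, the Metropolis dynamics of the Ising model on $\mathbb Z^d$ leaves the minus phase at time $e^{\beta\kappa_d+o(\beta)}$. We prove that for every $d\ge2$ and every $0<h<2$ the relaxation time is of exact order $e^{\beta\kappa_d}\beta^{-d(d-1)/(2(d+1))}$.

## 1. Introduction

The process $\sigma_t$ on $\mathbb Z^d$ starts from the all-minus configuration. The spin at $x$ flips at rate
$$\exp\Big(-\beta\Big[\sigma(x)\Big(h+\sum_{y\sim x}\sigma(y)\Big)\Big]_+\Big).$$
We identify a configuration with its set of plus sites. For finite $A\subset\mathbb Z^n$ with edge boundary $\partial A$, let $H_n(A)=|\partial A|-h|A|$. Put $\Gamma_0=0$ and
$$g_n(k)=\min_{|A|=k}H_n(A),\qquad \Gamma_n=\max_{k\ge0}g_n(k),\qquad \kappa_n=\frac{\Gamma_1+\dots+\Gamma_n}{n+1}.$$
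Thus $\Gamma_n$ is the energy of the $n$-dimensional critical droplet.

**Previous results.** Dehghanpour and Schonmann [DS1] showed that for $d=2$ the relaxation time is $e^{\beta\kappa_2+o(\beta)}$. Cerf and Manzo [CM1] obtained $e^{\beta\kappa_d+o(\beta)}$ in every dimension, for sufficiently small $h$. To my knowledge these are the best results on this problem. Prefactors are known in fixed boxes [BM], and for the first appearance of a critical droplet in a large planar box [BHS]. Neither result covers the growth and coalescence of droplets.

For a simplified irreversible growth model, the exponent was found in [DS2, CM2]. Bollobás, Griffiths, Morris, Rolla and Smith [BGMRS] determined the relaxation time of that model up to a constant factor in two dimensions. They discovered a correction caused by bootstrap percolation of droplets.

**New results.** Define
$$T_n=e^{\beta\kappa_n}\,\beta^{-\frac{n(n-1)}{2(n+1)}}.$$

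**Theorem 1.** Let $d\ge2$ and $0<h<2$. There are constants $0<c<C<\infty$, depending only on $d$ and $h$, such that for every local function $f$, as $\beta\to\infty$,
$$\sup_{t\le cT_d}|\mathbb Ef(\sigma_t)-f(-\mathbf 1)|\to0,\qquad \sup_{t\ge CT_d}|\mathbb Ef(\sigma_t)-f(+\mathbf 1)|\to0 .$$

This improves [CM1, Theorem 1.1] in two ways.

* The error factor $e^{o(\beta)}$ becomes a constant. This is new already for $d=2$, where the correction is $\beta^{-1/3}$. For $d=3$ it is $\beta^{-3/4}$.
* The smallness assumption on $h$ is removed, and no arithmetic condition on $h$ is needed.

The bound $h<2$ cannot be relaxed in general. For $d=2$ and $2\le h<4$ we have $\kappa_2=(4-h)/3$. The probability that a spin with no plus neighbour flips within distance $O(T_2)$ of the origin by time $CT_2$ is then $O(T_2^3e^{-\beta(4-h)})=O(1/\beta)$.

The proof also sharpens [CM1, Theorem 1.2] away from the crossover size. Put $L_n=\kappa_n-\kappa_{n-1}$.

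**Corollary 2.** Consider the process in a centred cube of side $e^{\beta L}$ with minus boundary conditions. If $L>L_d$, Theorem 1 holds unchanged. If $0<L<L_d$, then $\mathbb Ef(\sigma_t)$ tends to $f(-\mathbf1)$ when $te^{-\beta(\Gamma_d-dL)}\to0$, and to $f(+\mathbf 1)$ when $te^{-\beta(\Gamma_d-dL)}\to\infty$.

**Ideas and credit.** The faces of an $n$-dimensional droplet move at speed of order $1/T_{n-1}$. Relaxation occurs when droplets cover a fraction $\beta^{-(n-1)}$ of space, because they then coalesce by bootstrap percolation. For $n=2$ this is the mechanism of [BGMRS].

From [DS1, CM1] I take infected cubes, restricted ensembles and induction on plus boundary conditions. Lemma 6 adapts the control of space-time clusters in [CM1, Section 5] and extends it to rational fields. I also use the rectangles process of [AL], slicing into slabs as in [CC], and chronological paths as in [KS]. The main new steps are a finite-range comparison that loses only constants in the nucleation rates (Section 5), and a bound of the correct order on the speed of a face (Section 6).

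**Conventions.** Throughout, $\beta$ is large. The constants $c,C$ do not depend on $\beta$ and may change from line to line. "With high probability" means with probability tending to one. We write $a\ll b$ if $a\le e^{-\delta\beta}b$ for some fixed $\delta>0$. Distances are in the supremum norm. Put
$$I_n=e^{-\beta\Gamma_n},\qquad I_{-1}=1,\qquad \Theta=e^{\beta(\Gamma_d+1)}.$$

## 2. Preliminaries

### Coupling and finite chains

Each site carries two rate-one Poisson processes of *marks*, labelled $+$ and $-$. A mark sets the spin to its label if an attached uniform variable is smaller than the flip rate. This coupling is monotone in the initial condition, the boundary condition and $h$. With any boundary condition the energy is submodular:
$$H(\eta\cup\zeta)+H(\eta\cap\zeta)\le H(\eta)+H(\zeta).$$

We use three standard facts about a Metropolis chain with energy $G$ on a fixed finite graph. Let $\Phi(\eta,\mathcal A)$ be the minimum, over paths from $\eta$ to $\mathcal A$, of the maximal energy on the path. Let $\tau_{\mathcal A}$ be the hitting time of $\mathcal A$.

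**(M1)** If the initial law is at most $ae^{-\beta G}$, so is the law at all later times. Jumps from $\eta$ to $\eta'$ then occur at mean rate at most $ae^{-\beta\max(G(\eta),G(\eta'))}$. This follows from reversibility.

**(M2)** For $\eta\notin\mathcal A\cup\mathcal B$, we have $\mathbb P_\eta(\tau_{\mathcal A}<\tau_{\mathcal B})\le Ce^{-\beta(\Phi(\eta,\mathcal A)-\Phi(\eta,\mathcal B))}$. This is the usual bound by a ratio of capacities [BH].

**(M3)** Let $\mathcal K$ be a component of $\{G<\lambda\}$, and let $\zeta$ be a neighbour of $\mathcal K$ with $G(\zeta)=\lambda$. From any state of $\mathcal K$, with probability at least $c$, the chain exits $\mathcal K$ at $\zeta$ within time $Ce^{\beta(\lambda-\min_{\mathcal K}G)}$. This follows from the Freidlin–Wentzell estimates in [CM1, Corollary 2.10] and Markov's inequality.

### Energies

We use the edge-isoperimetric theorem [N, AgL]; see also [CM1, Section 4.2]. There is an increasing sequence $\gamma_k\subset\mathbb Z^n$ with $|\gamma_k|=k$ and $H_n(\gamma_k)=g_n(k)$. It passes through a copy of every *quasi-cube*, that is, every box whose sides differ by at most one. It goes from a quasi-cube $Q$ to the next one, $Q'=Q\cup F$, by adding a layer $F$ on a largest face, following the $(n-1)$-dimensional sequence. Hence
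$$g_n(|Q|+j)=H_n(Q)+g_{n-1}(j)\qquad(0\le j\le|F|).\tag{2.1}$$
If $A$ lies in a box with sides $a_i$, counting the lines that meet $A$ gives
$$H_n(A)\ge|A|\Big(\sum_i 2/a_i-h\Big),\tag{2.2}$$
with equality for the full box. Let $m_n$ be the smallest maximiser of $g_n$.

**Lemma 3.** Let $0<h<2$ and $n\ge1$.

(a) The function $g_n$ is subadditive, and $g_n(k)>0$ for $1\le k\le m_n$.

(b) If $k_1\le k\le k_2$, then $g_n(k)\ge\min(g_n(k_1),g_n(k_2))-\Gamma_{n-1}$.

(c) If $m_n\le k\le m_{n+1}$, then $g_{n+1}(k)\ge\Gamma_n$.

(d) $\kappa_n>\Gamma_{n-1}$.

*Proof.* (a) Subadditivity follows by taking unions of distant sets. It gives $g_n(k)\ge g_n(m_n)-g_n(m_n-k)>0$.

Now let $n\ge2$. The sides of the successive layers $F$ are nondecreasing, so by (2.2) the increments $H_{n-1}(F)$ change sign only once. Let $Q^*$ be the first quasi-cube whose layer $F^*$ has $H_{n-1}(F^*)\le0$. The energies of $\emptyset$ and the successive quasi-cubes increase strictly up to $E_n:=H_n(Q^*)$, and are nonincreasing afterwards. By (2.1) and (2.2), for $|Q|\le k\le|Q'|$,
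$$\min(H_n(Q),H_n(Q'))\le g_n(k)\le H_n(Q)+\Gamma_{n-1}.\tag{2.3}$$
By (a), $|F^*|>m_{n-1}$. Therefore $\Gamma_n=E_n+\Gamma_{n-1}$ and $m_n=|Q^*|+m_{n-1}$. Also, for every quasi-cube $Q$,
$$g_n(k)\ge H_n(Q)\qquad\text{whenever }|Q|\le k\le m_n.\tag{2.4}$$

(b) The cases $n=1$ and $k=0$ are clear, since $g_1(k)=2-hk$ for $k\ge1$. Otherwise let $|Q|\le k<|Q'|$. If $k_2<|Q'|$, then (2.1) and subadditivity give $g_n(k_2)\le g_n(k)+\Gamma_{n-1}$. If $k_2\ge|Q'|$, use (2.3) and the unimodality just proved.

(c) In dimension $n+1$, let $|Q|\le m_n<|Q'|$. Suppose $m_n\le k\le|Q'|$. Slicing $\gamma_k$ parallel to $F$ gives $g_{n+1}(k)\ge g_n(k)+2|F|$. The minimal perimeter is nondecreasing in the volume, because deleting the lexicographically last site does not increase the perimeter. So $g_n(k)\ge\Gamma_n-h|F|$, and $h<2$ gives the claim. For larger $k$, apply (2.4) to $Q'$.

(d) For $n\ge2$, let $a\le b$ be the shortest and longest sides of $Q^*$. The inequality $H_{n-1}(F^*)\le0$ forces $b\ge2(n-1)/h>n-1$, so $a+b\ge2n-1$. Moreover
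$$E_n=aH_{n-1}(F^*)+2|F^*|\le2|Q^*|/a.$$
Since $Q^*\times[1,b]$ is a quasi-cube,
$$E_{n+1}\ge bE_n+2|Q^*|\ge(2n-1)E_n.$$
We have $E_2\ge4-h\ge2\Gamma_1$. If $E_n\ge2\Gamma_{n-1}$, then $E_n\ge\frac23\Gamma_n$, and so $E_{n+1}\ge n\Gamma_n\ge2\Gamma_n$. Thus $\Gamma_2\ge3\Gamma_1>0$ and $\Gamma_n\ge n\Gamma_{n-1}$ for $n\ge3$. These inequalities imply (d). ∎

We have $\Gamma_n=\kappa_n+nL_n$. Hence (d) gives $L_1>0$ and $L_n>(n-1)L_{n-1}$ for $n\ge2$. Let $\ell_0=1$, and let $\ell_n$ be the largest power of two not exceeding $T_n/T_{n-1}$. For $n\ge1$,
$$I_nT_n\ell_n^n\asymp\beta^{-(n-1)},\qquad \ell_{n-1}\ll\ell_n,\qquad 1/I_{n-1}\ll T_n\ll1/I_n.\tag{2.5}$$

## 3. The upper bound

Fix an integer $q>2d/h$ with $h(q-1)>(d+1)(\Gamma_d+1)$. Let $Q_x=x+[0,q)^d$. Call $x$ *infected* from the first time $Q_x$ is all plus.

Removing $j<q$ sites from $Q_x$ does not decrease its perimeter, so it raises the energy by at least $hj$. Compare with the process in $Q_x$ with minus boundary conditions, started at the infection time. By (M1), the following fails with probability at most $C\Theta^{d+1}e^{-\beta h(q-1)}=o(1)$.

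> **Stability.** Up to time $\Theta$, for every infected $x$ with $|x|\le\Theta$, the cube $Q_x$ has fewer than $q$ minuses.

**Lemma 4.** Let $0\le n\le d$, and let $\mathcal N$ be a set of $d-n$ unit vectors along distinct axes. For all $x$, $u$ and $t\ge C/I_{n-1}$ there is an event with the following properties.

* It depends only on the marks in $(x+[-1,q]^d)\times(u,u+t]$.
* Its probability is at least $c\min(1,I_nt)$.
* If it occurs, and each $Q_{x+e}$ with $e\in\mathcal N$ has fewer than $q$ minuses at time $u$, then $x$ is infected by time $u+t$.

*Proof.* Let $Z=\bigcup_{e\in\mathcal N}Q_{x+e}$. Then $F=Q_x\setminus Z$ is an $n$-dimensional cube.

A $q$-cube with fewer than $q$ minuses has an all-plus slice perpendicular to each axis. A minus closest in $\ell^1$ to the intersection of these slices has at least $d$ plus neighbours, so it flips at any plus mark. Require that during $(u,u+1]$ there is no minus mark in $Z$, and that each site of $Z$ has a plus mark in each of $q$ equal subintervals. This has probability at least $c$, and it makes $Z$ all plus.

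It remains to study the chain on $Z\cup F$ with minus boundary conditions, started from $Z$. If $n=0$, one plus mark suffices. Let $n\ge1$, and write $g=g_n$, $m=m_n$ and $G=H_d-H_d(Z)$. For $A\subset F$ we have $G(Z\cup A)=H_n(A)$. Every axis-parallel line meeting $Z$ does so in an interval of length at least $q$. Submodularity therefore gives
$$G(\eta)\ge g(|\eta\cap F|)+h|Z\setminus\eta|\qquad\text{if }|Z\setminus\eta|<q.\tag{3.1}$$
Let $\omega_k=Z\cup\gamma_k$ for $0\le k\le q^n$, with the isoperimetric sequence placed in $F$. Note that $m<q^n$, since $H_n(F)<0$.

*Descent.* Suppose the chain is at $\omega_k$, where $m\le k<q^n$ and $k$ maximises $g$ on $[k,q^n]$. Let $k'$ be the first maximiser on $(k,q^n]$. With probability at least $c$, the next jump occurs within unit time and leads to $\omega_{k+1}$.

If $k+1<k'$, let $\mathcal K$ be the component of $\omega_{k+1}$ in $\{G<g(k')\}$. By (3.1) and Lemma 3(b), a path in $\mathcal K$ can reach neither $|\eta\cap F|\in\{k,k'\}$ nor $|Z\setminus\eta|=q-1$. The same two bounds show that $G\ge g(k')-\Gamma_{n-1}$ on $\mathcal K$. By (M3), with probability at least $c$ the chain exits at $\omega_{k'}$ within time $C/I_{n-1}$.

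Iterating, with probability at least $c$ the chain goes from $\omega_m$ to $\omega_{q^n}$ within a time $\theta=C/I_{n-1}$. The same argument with decreasing indices shows that, with probability at least $c$, it goes from $\omega_m$ to $\omega_0$ within time $\theta$ without returning to $\omega_m$.

*Ascent.* A *passage* is a piece of trajectory that leaves $\omega_0$ and reaches $\omega_m$ within time $\theta$, visiting neither state in between. By time reversal, passages start from $\omega_0$ at rate at least $ce^{-\beta G(\omega_m)}=cI_n$.

Let $\mathcal K_0$ be the component of $\omega_0$ in $\{G<\Gamma_n\}$. By (3.1) and Lemma 3(a), $G>0$ on $\mathcal K_0\setminus\{\omega_0\}$. By (M1), at each time $v\le c/I_n$, with probability at least $1/2$ the chain is at $\omega_0$ and has never left $\mathcal K_0$. At most one passage starts before it leaves $\mathcal K_0$. Hence $\omega_m$ is hit by time $v+\theta$ with probability at least $cI_nv$. Following this by a descent to $\omega_{q^n}$ proves the lemma. ∎

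An *$n$-box* is a box $P$ of thickness one along the $d-n$ axes of some $\mathcal N$, such that $P+e$ is already infected for all $e\in\mathcal N$. We say that $P$ is *filled* in a time interval if successive events of Lemma 4, at sites of $P$ and with integer times, infect all of it. This depends only on the marks in that time interval. Under Stability it implies actual infection.

We say *w.o.p.* when the failure probability is $O(e^{-K\beta})$ for every $K$. Such events may be assumed for all boxes and all integer starting times in the range $\Theta$ simultaneously.

An $n$-cube of side $a$ contains $ca^n$ sites whose events use disjoint sets of marks. So for $t\ge C/I_{n-1}$,
$$\mathbb P(\text{no event of Lemma 4 occurs in the cube within time }t)\le e^{-ca^nI_nt}.\tag{3.2}$$

**Proposition 5.**

(i) For $0\le n\le d$, an $n$-box whose $n$ sides are at least $a$ is filled w.o.p. in time $\beta^C(T_n+1/(I_na^n))$.

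(ii) For $1\le n\le d$, an $n$-cube with one infected site, whose side is a power of two not exceeding $\ell_n$, is filled w.o.p. in time $CT_n$.

(iii) For $1\le n\le d$ and small $\delta>0$, there is a power of two $a\in[\ell_n,e^{\delta\beta}\ell_n]$ such that an $n$-cube of side $a$ is filled in time $C_\delta T_n$ with probability at least $c$. If $n\ge2$, this probability tends to one.

*Proof.* Statement (i) for $n=0$ and statement (ii) for $n=1$ follow by repeating the trial of Lemma 4 with $n=0$. For each $n\ge1$, (ii) implies (i): cover the box by cubes as in (ii), of side comparable to $\min(a,\ell_n)$, and use (3.2) and (2.5). For $n=1$, (iii) follows from (3.2) and (ii), with $a=\ell_1$.

Let $n\ge2$, and assume the statements for smaller $n$.

*Two-neighbour rule.* Suppose an $n$-cube of side $a\ge\ell_{n-2}$ has infected neighbouring cubes along two distinct axes. Split it into $a^2$ boxes of dimension $n-2$, and fill them one diagonal at a time using (i). W.o.p. this takes time $\beta^CaT_{n-2}$.

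*Proof of (ii).* Take $a_0$ from (iii) in dimension $n-1$, with $\delta<\kappa_n-\Gamma_{n-1}$. Divide the cube into blocks of side $a_0$; a smaller cube is a single block. Fill the block of the infected site one face at a time, keeping a quasi-cube. By (i) and (2.5), w.o.p. this takes time at most
$$\beta^C\sum_{r\le a_0}\Big(T_{n-1}+\frac1{I_{n-1}r^{n-1}}\Big)\le\frac{\beta^Ce^{\delta\beta}}{I_{n-1}}\ll T_n.$$
Next fill the $n$ axis-parallel tubes of blocks through this block. By (iii), each cross-section is filled by independent attempts of duration $CT_{n-1}$ and success probability at least $c$. W.o.p. the tubes take time $C\ell_nT_{n-1}\le CT_n$. Finally, at most $n\ell_n/a_0$ rounds of the two-neighbour rule fill the other blocks. These take time $\beta^C\ell_nT_{n-2}\ll T_n$.

*Proof of (iii).* This is the argument of [AL]. Let $M$ be the largest power of two not exceeding $e^{\delta\beta}$, with $\delta$ so small that $M^n\ll\ell_{n-1}$. Take $a=M\ell_n$, and use blocks of side $\ell_n$.

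Call a block *lucky* if an event of Lemma 4 occurs within time $\alpha T_n$ at a site farther than $2q$ from its relative boundary. Blocks are lucky independently, with probability at least $p=c\alpha\beta^{-(n-1)}$. By (ii), w.o.p. all lucky blocks are filled by time $(\alpha+C)T_n$.

Under the two-neighbour rule, a filled cube of blocks increases its side by one if $n$ mutually perpendicular adjacent faces each contain a lucky block. So a cube of side $r_0=\lceil\beta^3\rceil$ blocks is filled from its own lucky blocks with probability at least
$$p\prod_{r\ge1}(1-e^{-pr^{n-1}})^n\ge p\exp(-Cp^{-1/(n-1)})\ge e^{-\delta\beta/2},$$
provided the constant $\alpha$ is large. There are at least $e^{\delta\beta}$ disjoint such cubes, so with high probability one is filled. Since $pr_0^{n-1}\ge c\beta^2$, with high probability every $(n-1)$-dimensional cube of blocks of side $r_0$ contains a lucky block. The rule then fills everything. It needs at most $M^n$ rounds, of total duration $\beta^CM^n\ell_nT_{n-2}\ll T_n$. ∎

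By (iii) with $n=d$, with high probability the origin is infected by time $CT_d$. After this stopping time, $\sigma$ dominates the stationary process in $Q_0$ with minus boundary conditions. By (2.2), the unique ground state there is all plus. Hence
$$\inf_{t\ge CT_d}\mathbb P(\sigma_t(0)=+1)\to1.\tag{3.3}$$

## 4. Subcritical fluctuations are local

A *chamber of rank $n\ge1$* is a finite box with plus boundary conditions on $d-n$ faces, perpendicular to distinct axes, and minus on the other faces. Let $G$ be its energy, normalised by $G(\emptyset)=0$.

A line perpendicular to a plus face has opposite spins at its two ends. It therefore never has fewer disagreeing edges than in the empty configuration. Summing over the $n$-dimensional slices gives $G(\eta)\ge g_n(|\eta|)$. Define
$$\mathcal R=\{\eta:|\eta|<m_n,\ G(\eta)<\Gamma_n\}.$$
Then $G>0$ on $\mathcal R\setminus\{\emptyset\}$, and $G\ge\Gamma_n$ on the outer boundary of $\mathcal R$.

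A *path* in a time-dependent set of sites consists of successive neighbours $x_0,\dots,x_k$ and times $u_0\le\dots\le u_{k+1}$, with $x_i$ in the set throughout $[u_i,u_{i+1}]$. Let $\rho[s,t]$ be the largest spatial diameter of a path of plus sites of the chamber during $[s,t]$. It is subadditive in the time interval. We also have:

> **Anchoring.** Cut $[s,t]$ at times when the configuration is contained in a set $b$. If $\rho\le r$ on every piece, then $\rho[s,t]\le(|b|+1)r$.

Indeed, the positions of a path at the cutting times lie in $b$, and consecutive ones are within distance $r$.

Call a stopping time $\tau$ *tame* if for every $K$ there is $r=r(K,d,h)$, **independent of the chamber**, such that
$$\mathbb P_\eta(\rho[0,\tau\wedge\Theta]>r)\le e^{-K\beta}$$
for all starting states under consideration and all large $\beta$. The threshold for $\beta$ may depend on the chamber. The expected number of jumps before $\Theta$ is at most $C\Theta$. So such a bound can be applied from all jump times simultaneously.

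**Lemma 6.** The exit time from $\mathcal R$ is tame.

*Proof.* Fix a connected component $\mathcal C$ of $\mathcal R$. The energies of configurations with at most $m_n$ sites lie in a finite set that does not depend on the chamber. So we can choose an irrational $h'>h$, independently of the chamber, whose energy $G'$ is strictly larger on the outer boundary of $\mathcal C$ than anywhere in $\mathcal C$. Let $\mathcal V$ be the corresponding finite set of values of $G'$, and let $\delta$ be its smallest gap. By irrationality, nested configurations with equal $G'$ are equal. Steps 1 and 2 concern the field $h'$.

*Step 1: uniqueness of bottoms.* Fix $\eta\in\mathcal C$. Put $E=G'(\eta)$ and $\mathcal L=\{\zeta\in\mathcal C:G'(\zeta)<E\}$. Let
$$\lambda=\Phi(\eta,\mathcal L),\qquad\mathcal D=\{\zeta:\Phi(\zeta,\mathcal L)<\lambda\}.$$
If $\mathcal L$ is empty, take instead $\lambda=\max_{\mathcal C}G'$ and $\mathcal D=\emptyset$. Let $\mathcal A$ be the component of $\eta$ in $\{G'\le\lambda\}\setminus\mathcal D$. Then $\mathcal A\subset\mathcal C$, and $G'\ge E$ on $\mathcal A$.

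We claim that $\omega\cap\eta$ and $\omega\cup\eta$ lie in $\mathcal A$ for all $\omega\in\mathcal A$. Argue by induction along a path in $\mathcal A$ from $\eta$. At a step $\omega\to\omega'$, exactly one of the two sets changes, say from $\zeta$ to $\zeta'$. The other has energy at least $E$. Submodularity thus gives
$$G'(\zeta)\le G'(\omega)\le\lambda,\qquad G'(\zeta')\le G'(\omega')\le\lambda.$$
Suppose $\zeta'\in\mathcal D$. Since $\zeta\notin\mathcal D$, we must have $G'(\zeta)=\lambda=G'(\omega)$. The sets $\zeta,\omega$ are nested, so $\zeta=\omega$, and then $\zeta'=\omega'\notin\mathcal D$. This contradiction proves the claim.

If $\omega\in\mathcal A$ has energy $E$, submodularity now forces $\omega\cap\eta$ and $\omega\cup\eta$ to have energy $E$. Hence $\omega=\eta$. In particular, $\mathcal C$ has a unique minimiser $b$.

*Step 2: the irrational field.* Let $\tau_E$ be the first time the chain leaves $\mathcal C$, hits $b$, or has energy less than $E$. We show by downward induction on $E\in\mathcal V$ that $\tau_E$ is tame. The induction starts above $\max\mathcal V$, where this time is zero.

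Start from $\eta\ne b$ of energy $E$. By (M2), except with probability $Ce^{-\delta\beta}$, the chain hits $\mathcal L$ before $\{G'>\lambda\}$, and after entering $\mathcal D$ it hits $\mathcal L$ before $\{G'\ge\lambda\}$. By Step 1, all other states of energy $E$ visited before $\tau_E$ then lie in $\mathcal D$.

List the distinct states of energy $E$ visited before $\tau_E$, in order of first visit. From one to the next, $\Phi(\cdot,\mathcal L)$ fails to decrease with conditional probability at most $Ce^{-\delta\beta}$. It cannot decrease $|\mathcal V|$ times in a row. So the list is longer than $k|\mathcal V|$ with probability at most $C_ke^{-k\delta\beta}$.

The excursions above level $E$ are controlled by the induction hypothesis. Anchoring to the union of the listed states, which has at most $k|\mathcal V|m_n$ sites, completes the induction.

*Step 3: the field $h$.* Let $\tau$ be the first time the $h$-chain is contained in $b$ or leaves $\mathcal C$. By (M2), the $h'$-chain hits $b$ before leaving $\mathcal C$, except with probability $Ce^{-\delta\beta}$. It dominates the $h$-chain. Step 2 therefore gives $r_0$ such that
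$$\mathbb P_\eta(\rho[0,\tau\wedge\Theta]>r_0)\le Ce^{-\delta\beta}\qquad(\eta\in\mathcal C).$$
Restart whenever $\rho$ exceeds $r_0$; the overshoot is at most $m_n$. Then $\rho[0,\tau\wedge\Theta]$ exceeds $k(r_0+m_n)$ with probability at most $(Ce^{-\delta\beta})^k$. So $\tau$ is tame. Apply this from all jump times before the exit from $\mathcal C$, and anchor to $b$. ∎

## 5. Walls, seeds and excess

From now on $\sigma$ is the process in $\Lambda=[-\Theta,\Theta]^d$ with minus boundary conditions. By finite speed of propagation, with high probability it agrees at the origin with the infinite-volume process up to time $T_d$. Let $D$ be a large constant, fixed in Lemma 8.

A *scenario* $S$ is a list of at most $d-1$ *walls* $(i,V_i,s_i)$ with distinct axes $i$. Here $V_i\subset\mathbb Z$ is a half-line or an interval of at least $2D+1$ points, with endpoints in $[-2\Theta,2\Theta]$. The $s_i\in[0,2\Theta]$ are integer times, nondecreasing along the list.

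The axes without a wall are *free*, and their number is the *rank* of $S$. The *slab* of $S$ is $\{x:x_i\in V_i\text{ for all walls}\}$. Let $s(S)$ be the last of the times $s_i$, or $0$ if there is no wall.

For $x$ in the slab, define a local process $\xi^x$ on $\Lambda_x=x+[-D,D]^d$. It starts from all minus, has minus boundary conditions, and uses the same marks as $\sigma$. At time $s_i$, the sites $y\in\Lambda_x$ with $y_i\notin V_i$ are frozen to plus. Simultaneous walls are inserted one after another. The unfrozen part of $\Lambda_x$ is always a chamber.

* The process $\xi^x$ *fails* when its unfrozen configuration is first outside the set $\mathcal R$ of the current chamber.
* The site $x$ is a *seed* from the first time $\xi^y$ fails, for $y=x$ or a neighbour $y$ of $x$ in the slab.
* The site $x$ is *in excess* at time $t\ge s(S)$ if $\sigma_t(x)=+1$ and $\xi^x_t(x)=-1$.

Sites outside the slab, or outside $\Lambda$, are never in excess.

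**Lemma 7.** If the final chamber of $\xi^x$ has rank $r$, then $\xi^x$ fails during $[s(S),s(S)+t]$ with probability at most $C(1+t)I_r$.

*Proof.* We claim that the law of the unfrozen configuration, restricted to the event of no failure so far, is at most $Ce^{-\beta G}$. Between insertions this bound is preserved by (M1).

Suppose an insertion freezes a nonempty set $W$ and lowers the rank from $j+1$ to $j$. For $\eta$ in the old set $\mathcal R$, submodularity and Lemma 3(a) give
$$G_{\rm old}(\eta)\ge G_{\rm new}(\eta\setminus W)+G_{\rm old}(\eta\cap W)\ge G_{\rm new}(\eta\setminus W).$$
This proves the claim.

If $\eta\setminus W$ is outside the new set $\mathcal R$, then either $G_{\rm new}(\eta\setminus W)\ge\Gamma_j$ or $m_j\le|\eta|<m_{j+1}$. In both cases $G_{\rm old}(\eta)\ge\Gamma_j$, using Lemma 3(c) in the second. So failure at an insertion has probability at most $CI_j\le CI_r$. After the last insertion, failures occur at mean rate at most $CI_r$, by (M1). ∎

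**Lemma 8.** If $D$ is large, then with high probability the following holds for all $S$ and all $t\in(s(S),\Theta]$. If $x$ enters the excess at time $t$, there is a mark at $(x,t)$. Moreover, $x$ is a seed or has a neighbour that is already in excess.

*Proof.* There are at most $C\Theta^{4d}$ relevant pairs $(S,y)$. Each local process passes through at most $d$ chambers. By Lemma 6, we can choose $D$ so that, with high probability, no $\xi^y$ has a path of unfrozen plus sites of diameter at least $D-1$ before its failure and by time $\Theta$.

Excess at $x$ can only be created at a mark. By monotonicity, some neighbour $y$ then has $\sigma(y)=+1$ and $\xi^x(y)=-1$. In particular $y$ lies in the slab.

If $y$ is not in excess, then $\xi^y(y)>\xi^x(y)$. Trace this disagreement backwards in time. Each disagreement in $\Lambda_x\cap\Lambda_y$ is created next to an earlier one, or next to a site of $\Lambda_y\setminus\Lambda_x$. We obtain a path of unfrozen plus sites of $\xi^y$ from the inner boundary of $\Lambda_x$ to $y$. Its diameter is at least $D-1$. So $\xi^y$ has failed, and $x$ is a seed. ∎

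All deterministic arguments below take place on this event. Any excess point can then be *traced back* along a path of excess points, moving only at marks, until a seed or a prescribed time $t_0\ge s(S)$ is reached.

A *child* of $S$ is obtained by appending one wall. The following facts are immediate from the coupling.

* The excess of a child is contained in the excess of $S$.
* The two coincide at sites farther than $D$ from the newly frozen set.
* A seed of the child strictly before the new insertion time is a seed of $S$.

Let $S$ have rank $n$. Partition its free coordinates into cubes of side $\ell_n$, called *cells* and indexed by $\mathbb Z^n$. A *region* is a box contained in $\Lambda$ and in the slab, whose sides along the walled axes are at most $\beta^2$. For a region $U$ and a set $Y$ of cells, let $U[Y]$ be the part of $U$ whose free coordinates lie in $Y$.

For each value of the free coordinates, at most $C$ sites of $U$ have a final chamber of rank $n$. The others, at most $\beta^{2d}$ in number, have higher rank. Since $I_{n+1}\ll I_n$, Lemma 7 and (2.5) give, for every cell $z$ and fixed $\varepsilon\in(0,1]$,
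$$\mathbb P\big(\text{a site of }U[z]\text{ becomes a seed during }[s(S),s(S)+\varepsilon T_n]\big)\le C\varepsilon\beta^{-(n-1)}.\tag{5.1}$$
Here $C$ does not depend on $\varepsilon$. This event depends only on the marks within distance $D+1$ of $U[z]$. **Only this spatial independence is used below.**

## 6. The speed of growth

The *size* of a box of cells is its longest side. Write $R^+$ for the box $R$ enlarged by one cell in every direction.

Given a finite set $Y$ of cells, start from its singletons. While two boxes are within distance $3$, replace them by the smallest box containing both. The final family $\langle Y\rangle$ is the minimal cover of $Y$ by boxes at mutual distance at least $4$. It does not depend on the order of merging, and it increases with $Y$. The enlarged boxes $R^+$, $R\in\langle Y\rangle$, are at mutual distance at least $2$.

Every box formed in this process is *spanned* by $Y$: it meets $Y$, and so does the union of any three consecutive slices of it. If a box of size at least $r$ is formed, then a box of size in $[r,2r]$ is present at some stage [AL].

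Suppose $Y$ contains each cell with probability at most $p$, and its restrictions to sets at mutual distance at least $2$ are independent. Using separated triples of slices, we get
$$\mathbb P(\text{a given box of size }r\text{ is spanned})\le(3r^{n-1}p)^{\max(1,\lfloor r/4\rfloor)}.\tag{6.1}$$

**Proposition 9.** For $2\le n\le d$ there are $C_n,\varepsilon_n>0$ such that, with high probability, the following two statements hold. They hold simultaneously for all scenarios $S$ of rank $n$, regions $U$, integers $t_0\ge s(S)$ and reals $t_*\in[t_0,\Theta]$.

**Speed$(n)$.** Choose a free axis and an orientation as "up", and measure heights from the bottom of $U$. Suppose $U$ has no seed up to time $t_*$ and no excess at time $t_0$. Suppose that during $[t_0,t_*]$ its outer boundary has no excess, except below the bottom face. Then all excess in $U$ during $[t_0,t_*]$ has height at most
$$C_n\big(\beta+(t_*-t_0)/T_{n-1}\big).$$

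**Hull$(n)$.** Suppose $t_*\le t_0+\varepsilon_nT_n$, and that the outer boundary of $U$ has no excess during $[t_0,t_*]$. Suppose $U[Y]$ contains all excess of $U$ at time $t_0$, and all seeds of $U$ up to time $t_*$. Then all excess in $U$ during $[t_0,t_*]$ lies in $\bigcup_{R\in\langle Y\rangle}U[R^+]$.

We prove that Speed$(n)$ implies Hull$(n)$, that Speed$(2)$ holds, and that Hull$(n)$ implies Speed$(n+1)$.

### 6.1 Speed$(n)$ implies Hull$(n)$

We may assume that every cell of $Y$ meets $U$. Let $u$ be the first time a site $x\in U$ outside the stated union is in excess. This site is not a seed, so it has a neighbour $y$ already in excess. Then $y\in U[R^+]$ for some $R\in\langle Y\rangle$.

Call the direction $x-y$ up. Let $U'$ be the part of $U[R^+]$ above $R$. Then $y$ has height $\ell_n$ in $U'$. The enlarged boxes are not adjacent, so $U'$ satisfies the hypotheses of Speed$(n)$ up to any time before $u$. Hence
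$$\ell_n\le C_n(\beta+\varepsilon_nT_n/T_{n-1}).$$
This is false if $\varepsilon_n$ is small.

### 6.2 Set-up for Speed$(n+1)$, $n\ge1$

It suffices to find integers $w\le C\beta$ and $\Delta\ge c\beta T_n$ such that the height stays at most $w$ whenever $t_*\le t_0+\Delta$. One then repeats the statement on the part of $U$ above height $w$, from time $t_0+\Delta$. By stopping when height $w+1$ is first reached, we may assume that $U$ has height at most $w+1$.

There are at most $C\Theta^{7d}$ choices of $S$, $U$, $t_0$ and the vertical direction. We fix one. It suffices to bound the probability of the exceptional events by $e^{-K\beta}$, for a large constant $K=K(d,h)$.

Let $B=\lfloor\beta\rfloor$. We will choose a large multiple $J$ of $20$, and then a small $\varepsilon>0$. Divide the heights into *layers* $0,1,\dots,3B$. Each layer consists of $J$ *sublayers* of thickness $D+1$. Set $w=(3B+1)J(D+1)$. Let $U_k$ be the part of $U$ consisting of the last sublayer of layer $k$ and everything above it.

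Put $t_s=t_0+s\lfloor\varepsilon T_n\rfloor$ and $\Delta=t_B-t_0$. *Step $s$* is the interval $[t_{s-1},t_s]$, for $1\le s\le B$. All assertions about excess concern times up to $t_*$. Our goal is to show that $U_{3B}$ has no excess.

Cells now have side $\ell_n$ in the $n$ horizontal free directions. They are the cells of any child obtained by walling the vertical axis.

For $3\le j\le J-2$, the *thin child* $S_{s,k,j}$ is inserted at time $t_{s-1}$. Its vertical interval consists of sublayers $j-1,j,j+1$ of layer $k$. In sublayer $j$, its excess equals that of $S$.

Let $X_{s,k,j}$ be the set of cells in which a site of $U$ becomes a seed of this child during step $s$. The child has no earlier seed in $U$, because $S$ has none. The set $X_{s,k,j}$ satisfies (5.1), and depends only on the marks in sublayers $j-2,\dots,j+2$ of layer $k$. For $k>3B$, put $X_{s,k,j}=\emptyset$.

### 6.3 Proof of Speed$(2)$

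Here $n=1$. From a given site, a chronological chain of $\ell_1$ marks at successive neighbours exists within a step with probability at most $(4d\varepsilon T_1)^{\ell_1}/\ell_1!\le(C\varepsilon)^{\ell_1}$. So we may assume that every traced path moves less than one cell length during a step.

For cells $z\in\mathbb Z$, set $y_0(z)=0$ and
$$a_s(z)=\max_{|z'-z|\le2}y_{s-1}(z'),\qquad y_s(z)=\min\{k>a_s(z):X_{s,k,3}\cap[z-2,z+2]=\emptyset\}.$$

Suppose $y_B(z)>3B$ for some $z$. Following maximisers backwards gives cells $z_0,\dots,z_B$ with $|z_s-z_{s-1}|\le2$. At least $2B$ of the layers $k\in[1,3B]$ lie strictly between $y_{s-1}(z_{s-1})$ and $y_s(z_s)$ for some $s$. For each of them, $X_{s,k,3}$ meets $[z_s-2,z_s+2]$. Different layers are independent. Summing over the cells and over the set of values $y_s(z_s)\le3B$, the probability is at most
$$C\Theta\,5^B2^{3B}(C\varepsilon)^{2B}\le e^{-K\beta}$$
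for small $\varepsilon$. So we may assume that all $y_s(z)\le3B$.

We claim, by induction on $s$, that $U_{y_s(z)}[z]$ has no excess during step $s$. Put $k=y_s(z)$. At time $t_{s-1}$ there is no excess in $U$ in or above layer $k$, over the cells $[z-2,z+2]$.

Suppose there is an excess point in $U_k[z]$, and trace it back. The path meets no seed in $U$, and can leave $U$ only through the bottom. So it visits sublayer $3$ of layer $k$, over $[z-1,z+1]$. There it is in excess for $S_{s,k,3}$.

Trace this point back in the child. The new path stays in $U$, in layer $k$, over $[z-2,z+2]$. It cannot reach time $t_{s-1}$. So it ends at a seed of the child, contrary to the choice of $k$. This proves the claim, and hence Speed$(2)$.

### 6.4 Hull$(n)$ implies Speed$(n+1)$, for $n\ge2$

We move a front up by two layers per step. The excess above the front will be covered by *towers*.

**Open layers.** For a box $R$ of cells, put $X=\bigcup_jX_{s,k,j}\cap R$. Call the triple $(R,k,s)$ *open* if some box of $\langle X\rangle$ meets $X_{s,k,j}$ for every $j\in[3,J-2]$. If $R$ has size at most $2B$, then
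$$\mathbb P((R,k,s)\text{ is open})\le C_J\beta^{n-J/5}.\tag{6.2}$$
To see this, note that each cell belongs to $X_{s,k,j}$ with probability at most $C/\beta$. If the box in the definition has size at least $J$, then $X$ spans a box of size in $[J,2J]$, and (6.1) applies. Otherwise a box of size less than $J$ meets each of the $J/5$ independent sets with $j\equiv3\pmod5$. In each case there are at most $C_J\beta^n$ possible boxes.

Call two triples *separated* if their layers differ, or their boxes are at distance at least $2$. Pairwise separated triples are open independently. Put $N=\lceil\beta/\log\beta\rceil$. A box of size at most $2B$ contains at most $C\beta^{2n+2}$ triples with $k\le3B$. Hence the following fails with probability at most $C\Theta^{2d}(C_J\beta^{3n+2-J/5})^N$, which is below $e^{-K\beta}$ for large $J$.

> **(G1)** No box of size at most $2B$ contains $N$ pairwise separated open triples.

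**Seeds on the front.** Let $S_s$ be the child inserted at time $t_{s-1}$ whose vertical interval is the half-line starting at the bottom of $U_{2s-2}$. Let $X_s$ be the set of cells in which a site of $U_{2s-2}$ becomes a seed of $S_s$ during step $s$.

> **(G2)** Let $P$ be a box of size in $[B-2,2B]$, sliced perpendicular to a longest side. Let $u\mapsto s(u)\in[1,B]$ be any function on the slices with at most $2N$ jumps. Then fewer than $B/4$ slices $u$ meet $X_{s(u)}$.

There are at most $(2B^2)^{2N+1}\le e^{C\beta}$ such functions. By (5.1), each slice meets a given $X_s$ with probability at most $C\varepsilon$. Slices of the same parity are independent, whichever steps are assigned to them. So (G2) fails with probability at most $e^{C\beta}(C\varepsilon)^{B/8}$. This is below $e^{-K\beta}$ for small $\varepsilon\le\varepsilon_n$.

The rest of the argument is deterministic, given (G1), (G2) and Hull$(n)$.

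**Towers.** There are no towers at step $0$. At step $s$, let $Y_s$ be the union of $X_s$ and the towers of step $s-1$. Put
$$\mathcal B_s=\{P^+:P\in\langle Y_s\rangle\}.$$
Each tower of step $s-1$ lies in exactly one $R\in\mathcal B_s$, and is called a *predecessor* of $R$. For $R\in\mathcal B_s$ define:

* its *base* $a(R)$, the maximum of $2s-2$ and the tops of its predecessors;
* its *top* $y(R)$, the least $k>a(R)$ such that $(R,k,s)$ is not open.

The box $R$ is a *tower of step $s$* if $y(R)>2s$.

A tower $R$ carries $\lambda(R)=y(R)-a(R)-1$ open triples. Its relative height $r(R)=y(R)-2s\ge1$ satisfies
$$r(R)+1\le\lambda(R)+\sum_{R'\text{ predecessor of }R}r(R').$$
Sum this over the tree consisting of $R$ and all its iterated predecessors. We obtain
$$r(R)+\#\{\text{towers in the tree}\}\le\#\{\text{open triples carried by the tree}\}.\tag{6.3}$$

These triples are pairwise separated. If one tower precedes another, their ranges of layers are disjoint. Otherwise the two lie in distinct boxes of some $\mathcal B_s$, and so are at distance at least $2$. The same reasoning applies to the union of the trees of several towers of one step.

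**All boxes have size less than $B$.** Suppose not, and let $s$ be the first step at which this fails. Compute $\langle Y_s\rangle$ starting from the previous towers and the cells of $X_s$. At some stage there is a box $P$ of size in $[B-2,2B]$. It is spanned by $X_s$ together with the towers of step $s-1$ that it contains.

Let $\mathcal F$ consist of these towers and their iterated predecessors. All of them lie in $P$. By (6.3) and (G1), $|\mathcal F|<N$.

Project onto a longest side of $P$. For a slice $u$, let $s(u)$ be the earliest step of a member of $\mathcal F$ whose projection contains $u$. Put $s(u)=s$ if there is none. This function has at most $2N$ jumps.

Divide the slices into consecutive groups of three. Discard the at most $2N$ groups containing an endpoint of the projection of a member of $\mathcal F$. On any remaining group, $s(u)$ has a constant value $s'$. There are two cases.

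* If $s'=s$, the group meets no member of $\mathcal F$. Since $P$ is spanned, the group meets $X_s$.
* If $s'<s$, the group passes through the interior of a tower $R^+\in\mathcal F$, with $R\in\langle Y_{s'}\rangle$, and misses all its predecessors. Since $R$ is spanned by $Y_{s'}$, the group meets $X_{s'}$.

So at least $\lfloor(B-2)/3\rfloor-2N\ge B/4$ slices $u$ meet $X_{s(u)}$. This contradicts (G2).

All boxes therefore have size less than $B$. Applying (6.3) and (G1) again, every top is at most $2B+N\le3B$.

**The towers cover the excess.** We prove the following by induction on $s$.

> $(*)$ During step $s$, the excess of $U$ in or above layer $2s-1$ lies in $\bigcup_{R\in\mathcal B_s}\big(U[R]\setminus U_{y(R)}\big)$.

By the induction hypothesis, at time $t_{s-1}$ the excess of $U_{2s-2}$ lies over the previous towers. Moreover, for each $R\in\mathcal B_s$, the set $U_{a(R)}[R]$ has no excess at that time. For $s=1$, both facts hold by assumption.

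Apply Hull$(n)$ to $S_s$ on the region $U_{2s-2}$, with the set $Y_s$. In and above layer $2s-1$, the excess of $S_s$ equals that of $S$. So during step $s$ this excess lies in $\bigcup_{R\in\mathcal B_s}U[R]$.

Fix $R\in\mathcal B_s$, and put $k=y(R)\ge2s-1$. We have just shown that during the step the outer boundary of $U[R]$ has no excess in or above layer $k$. Apply Hull$(n)$ to each thin child $S_{s,k,j}$, on the part of $U[R]$ in its slab. It shows that the excess of $U[R]$ in sublayer $j$ lies over the enlarged boxes of $\langle X_{s,k,j}\cap R\rangle$.

Suppose $U_k[R]$ has an excess point during the step, and trace it back. In and above layer $k$, the path cannot meet a seed, leave $U[R]$, or reach time $t_{s-1}$. So it contains a piece that crosses sublayers $J-2,\dots,3$ of layer $k$ without leaving them.

Let $X=\bigcup_jX_{s,k,j}\cap R$. The enlarged boxes of $\langle X\rangle$ are not adjacent, so this piece lies over a single $P^+$ with $P\in\langle X\rangle$. For each $j$, it visits an enlarged box of $\langle X_{s,k,j}\cap R\rangle$. That box, before enlargement, must be contained in $P$. Hence $P$ meets every $X_{s,k,j}$, and $(R,k,s)$ is open. This contradicts the definition of $y(R)$, and proves $(*)$.

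All tops are at most $3B$, so $(*)$ shows that $U_{3B}$ has no excess. This proves Speed$(n+1)$ and completes the proof of Proposition 9. ∎

## 7. Proofs of the main results

**Proof of Theorem 1.** Take the scenario without walls, with $U=\Lambda$ and $t_0=0$. There is no excess at time $0$, and never any outside $\Lambda$. For $\varepsilon\le\varepsilon_d$, let $Y$ be the set of cells containing a seed of $\Lambda$ by time $\varepsilon T_d$. By Hull$(d)$, with high probability all excess up to that time lies over the enlarged boxes of $\langle Y\rangle$.

By (5.1) and (6.1), the probability that $\langle Y\rangle$ has a box of size at least $B$ is at most $e^{C\beta}(C\varepsilon)^{\lfloor B/4\rfloor}$. This tends to zero for small $\varepsilon$. The probability that the origin lies over the enlargement of a smaller box is at most
$$\sum_{1\le r<B}Cr^{2d}\big(C\varepsilon(r/\beta)^{d-1}\big)^{\max(1,\lfloor r/4\rfloor)}.$$
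For small $\varepsilon$ this tends to zero by dominated convergence, since $d\ge2$. So with high probability the origin is never in excess up to time $\varepsilon T_d$.

By Lemma 7 and (M1), uniformly for $t\le T_d$,
$$\mathbb P(\xi^0_t(0)=+1)\le C(1+t)I_d+\sum_{\eta\in\mathcal R\setminus\{\emptyset\}}e^{-\beta G(\eta)}\to0.\tag{7.1}$$
Hence $\sup_{t\le\varepsilon T_d}\mathbb P(\sigma_t(0)=+1)\to0$. Together with (3.3), translation invariance and a union bound over the support of $f$, this proves the theorem. ∎

**Proof of Corollary 2.** Let $L>L_d$. The lower bound follows by monotonicity. The upper bound follows from Proposition 5(iii) with $\delta<L-L_d$, since that construction stays inside the cube.

Let $0<L<L_d$. Lemma 8 holds, with the same proof, for the process in the cube. If $te^{\beta dL}I_d\to0$, Lemma 7 shows that with high probability the cube has no seed by time $t$. It then has no excess, and the bound (7.1) gives the first limit.

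Suppose instead that $te^{\beta dL}I_d\to\infty$. Apply (3.2) and Proposition 5(ii) to a central sub-cube whose side is a power of two comparable to $e^{\beta L}$. Since $T_d\ll e^{\beta(\Gamma_d-dL)}$, with high probability this sub-cube is infected by time $t$. The second limit follows as in (3.3). ∎
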